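\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\rightsquigarrow}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{Pr}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\1}{\boldsymbol{1}}

\begin{document}
\begin{center}
{\bf REGULAR VARIATION AND STABLE LIMITS FOR\\ NONLINEAR MARKOV CHAINS ON A LATTICE}
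\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
A Markov chain with a nonnegative component at each site of $\ZZ^d$ is updated by a local random map that is asymptotically linear at high levels and either dissipates or conserves mass on average. Every ergodic stationary version with a moment of low order is shown to be either bounded or multivariate regularly varying, with an exact Pareto tail. The index $\alpha$ and the back-and-forth tail chain depend on the linear limit only. The exceedances of a high level converge to a compound Poisson process, with a positive extremal index. In the conservative case with $1+2/d<\alpha<2$, the fluctuations of the field converge to the solution of the heat equation driven by a totally skewed stable noise. No continuity, monotonicity, irreducibility or mixing is assumed of the chain. Applications include nonlinear stochastic heat equations beyond the square-integrable regime and critical branching random walks in a random environment.
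\end{quote}

% =====================================================================
\section{Introduction}
\label{S:intro}

Let $d\ge1$ and let $\N$ be a finite symmetric set that contains the origin and generates $\ZZ^d$. We study random fields obeying the recursion
\begin{equation}
\label{E:MC}
 X_t(x)=\Psi\bigl((X_{t-1}(x+z))_{z\in\N},\,(\eps_t(x+z))_{z\in\N}\bigr),
 \qquad t\in\ZZ,\ x\in\ZZ^d,
\end{equation}
where
\begin{itemize}
\item[(i)] the $\eps_t(x)$ are independent copies of a random element $\eps$ of a measurable space $\mathbb S$, and $\eps_t$ is independent of $\F_{t-1}=\sigma(X_s,\eps_s:s\le t-1)$;
\item[(ii)] $\Psi:\XX^\N\times\mathbb S^\N\to\XX$ is measurable, with $\XX$ a Borel subset of $[0,\infty)$.
\end{itemize}
Thus $\{X_t\}$ is a Markov chain with infinitely many interacting components. We assume that it is asymptotically linear:
\begin{equation}
\label{E:AR}
 X_t=A_tX_{t-1}+R_t,
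\end{equation}
with independent random band matrices $A_t$ and a remainder $R_t$ of smaller order than $X_{t-1}$ when the latter is large. The mean mass is either dissipated at high levels, in which case $\Psi$ is essentially arbitrary at moderate ones, or it is conserved.

Our aim is to show that the law of $A_t$ determines the extremal behaviour of the chain up to a single constant. Let $\alpha$ be the order at which the moments of products of the $A_t$ cease to be bounded. Under the conditions of section~\ref{S:dual}, every unbounded, ergodic, stationary solution of \eqref{E:MC} has the following properties.
\begin{itemize}
\item[(a)] $\Pr(X_0(0)>u)\sim cu^{-\alpha}$ with $0<c<\infty$. All finite-dimensional distributions are regularly varying, with limit measures depending on the law of $A_t$ only (Theorem~\ref{T:MRV}).
\item[(b)] High exceedances form a compound Poisson process in space and time, and maxima have a Fr\'echet limit with positive extremal index (Theorem~\ref{T:Poisson} and Corollary~\ref{C:max}).
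\item[(c)] In the conservative case without drift, if $\alpha<2$, the large-scale fluctuations solve a heat equation driven by $\alpha$-stable noise without negative jumps (Theorem~\ref{T:stable}). This is so although the noise in \eqref{E:MC} has moments of all orders.
\end{itemize}

For real-valued chains, the description of extremes by a tail chain goes back to Smith \cite{Smith} and Perfekt \cite{Perfekt}. Segers \cite{Segers} found the back-and-forth tail chain and deduced multivariate regular variation; see \cite{BS,JS} for vector-valued processes. In that theory, regular variation of the stationary law is a hypothesis. In finite dimensions it can often be verified by the renewal methods of Kesten \cite{Kesten73} and Goldie \cite{Goldie}; see \cite{ABB,GLP,Mirek}. To pass from the tail chain to limit theorems, one usually adds mixing and anticlustering conditions \cite{BP,DH} or a drift condition \cite{MW}.

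On a lattice, the closest earlier results concern the linear recursion $X_t=\xi_tPX_{t-1}$, with $P$ a random walk kernel and independent weights $\xi_t(x)$ of mean one. Its solution is the partition function of a directed polymer. Junk and Lacoin \cite{JL} proved that in weak disorder its tail lies between two multiples of $u^{-\alpha}$. Its fluctuations are Gaussian if $\alpha>2$ \cite{LZ}, and their order of magnitude for $\alpha<2$ was found up to a factor $n^{o(1)}$ in \cite{JunkF,JL}. For a nonlinear stochastic heat equation in $d\ge3$, Gu and Li \cite{GuLi} obtained Gaussian fluctuations when the noise is sufficiently weak.

Outside such a perturbative regime, a nonlinear chain lacks the structure on which these works rely. Its stationary solution is not given by a formula. It need not be unique, mixing, or even a function of the innovations (Example~\ref{Ex:frozen}). The main new idea is a way of doing without all of this. We show that an extreme of size $u$ is, up to a small error, a value of the field at a \emph{fixed} level multiplied by a factor that depends on the later innovations only (Proposition~\ref{P:rep}). Everything that is unknown about the chain is then confined to that fixed level, where the ergodic theorem suffices. Regular variation, anticlustering and asymptotic independence thereby become conclusions.

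Several ingredients are adapted from earlier work. The coarse-grained moment estimate in Lemma~\ref{L:N} follows an idea of Junk \cite{JunkL}. Controlling overshoots, and using that mass must localize in order to grow, is the strategy of \cite{JL}; for polymers, \eqref{E:level} below is their upper bound. Proposition~\ref{P:Liouville} is a Choquet--Deny argument in the tradition of \cite{Kesten74}, and the telescoping in section~\ref{S:clusters} is a standard device; compare \cite{Jak}.

Sections~\ref{S:dual} and~\ref{S:harmonic} treat the products of the $A_t$, and section~\ref{S:linear} links them to the nonlinear chain. Statements (a), (b) and (c) are proved in sections~\ref{S:MRV}, \ref{S:clusters} and~\ref{S:stable}. Section~\ref{S:examples} contains an existence result and examples.

We use the following notation. The sum of the absolute values of the entries of a vector or matrix is $|\cdot|$, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable. For $x\in\ZZ^d$, let $\|x\|$ be the least number of steps from $\N$ that add up to $x$. For $i=(t,x)$ put $X_i=X_t(x)$ and $\|i\|=|t|\vee\|x\|$. The set $\ZZ^{1+d}$ is ordered lexicographically, time first, and its origin is $o$. A \emph{test function} is a bounded Lipschitz function of finitely many nonnegative variables that vanishes near zero. Convergence in law is written $\dto$. Constants $C$ may change from line to line.

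% =====================================================================
\section{The dual chain}
\label{S:dual}

Three conditions are needed: one on the form of $\Psi$ at high levels, one on the balance of mass, and one on the stationary solution.

\begin{condition}
\label{C:phi}
There are a measurable map $\phi:\mathbb S\to(0,\infty)^\N$ and $0<\kappa<1$ such that, for every $q\ge1$, $\E|\phi(\eps)|^q<\infty$ and
\[
 \bigl\|\Psi\bigl(w,(\eps_1(z))_{z\in\N}\bigr)-\phi(\eps_1(0))\cdot w\bigr\|_q
 \le C_q(1+|w|)^{1-\kappa},\qquad w\in\XX^\N .
\]
The support of the law of $\phi(\eps)$ contains vectors $a$ and $b$ with $0<a_z<b_z$ for all $z$, $|a|<1<|b|$ and $\sum_z zb_z=0$.
\end{condition}

The support assumption holds, for instance, if $\phi_z(\eps)=\xi p(z)$, where $p$ is a symmetric probability with support $\N$ and $\xi>0$ takes values on both sides of one. No non-arithmeticity assumption will be required.

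Put $A_t(x,x+z)=\phi_z(\eps_t(x))$ for $z\in\N$, the other entries being zero, and define $R_t$ by \eqref{E:AR}. The rows of $P=\E A_t$ sum to $m=\E|\phi(\eps)|$.

Let $\M$ be the set of nonnegative summable matrices $\mu$ with a fixed finite number of rows and with columns $\mu(x)$, $x\in\ZZ^d$. We write $\M_1$ if there is one row, and $\delta_0\in\M_1$ for the unit mass at the origin. Let $|\mu|_q$ be the $\ell^q$ norm of $x\mapsto|\mu(x)|$. The \emph{dual chain} started from $\mu$ is
\[
 Z_n=\mu A_0A_{-1}\cdots A_{-n+1},\qquad Z_0=\mu,
\]
and we put $W=\sup_n|Z_n|$. Note that $Z_n$ is independent of $\F_{-n}$ and that
\begin{equation}
\label{E:dual}
 \mu X_0=Z_nX_{-n}+\sum_{k<n}Z_kR_{-k}.
\end{equation}
Define
\[
 \alpha=\sup\{q\ge1:\ \textstyle\sup_n\E|Z_n|^q<\infty\text{ when }\mu=\delta_0\}.
\]

\begin{condition}
\label{C:mass}
One of the following holds:
\begin{itemize}
\item[(D)] \emph{(dissipative case)} $m<1$;
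\item[(C)] \emph{(conservative case)} $m=1$, $d\ge3$, $\alpha>1+2/d$, and $\E\Psi(w,(\eps_1(z))_z)=\E\phi(\eps)\cdot w$ for all $w$.
\end{itemize}
\end{condition}

\begin{condition}
\label{C:stat}
The field $(X_i,\eps_i)$ is stationary under the shifts of $\ZZ^{1+d}$, and $(X_i)$ is ergodic under this group. Moreover $\E X_o^{p_0}<\infty$, where $p_0=1$ in case~{\rm(D)} and $p_0$ is some number larger than $1+2/d$ in case~{\rm(C)}.
\end{condition}

These conditions are in force up to the end of section~\ref{S:stable}. Put $\theta=\E X_o$. In case~(D) we have $\alpha>1$, because $\E|Z_n|^q\le(\E|\phi(\eps)|^q)^n|\mu|^q$. So in both cases we may take $p_0<\alpha\wedge2$.

Let $\Gamma(q)=\E W^q$ for $\mu=\delta_0$. It is finite for $1\le q<\alpha$: use Doob's inequality in case~(C), and interpolation with $\E|Z_n|=m^n$ in case~(D). By positivity and Minkowski's inequality,
\begin{equation}
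\label{E:Gamma}
 |\mu|_\infty^q\,\Gamma(q)\le\E W^q\le|\mu|^q\,\Gamma(q),\qquad \mu\in\M,\ q\ge1.
\end{equation}
We often use the following consequences of Burkholder's inequality \cite{HH} for martingale differences $\Delta_i$:
\begin{equation}
\label{E:mart}
 \E\Bigl|\sum\Delta_i\Bigr|^p\le C\sum\E|\Delta_i|^p\quad(1\le p\le2),\qquad
 \Bigl\|\sum\Delta_i\Bigr\|_p^2\le C\sum\|\Delta_i\|_p^2\quad(p\ge2).
\end{equation}
They also hold if $\Delta_t(x)$ is a function of $X_{t-1}$ and $(\eps_t(x+z))_{z\in\N}$ with mean zero given $\F_{t-1}$. Indeed, $\ZZ^d$ splits into finitely many classes in each of which the sets $x+\N$ are disjoint.

The influence of the remote past is measured by
\[
 N(\mu)=\Bigl(\sum_{n\ge0}|\mu P^n|_{p_0}^{p_0}\Bigr)^{1/p_0}.
\]
Below, $\delta\in(0,1)$ is a small constant, which we decrease when convenient.

\begin{lemma}
\label{L:N}
For $\mu\in\M$ and $n\ge1$ we have $N(\mu)\le C|\mu|$ and
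\[
 \sum_{k\ge0}\E|Z_k|_{p_0}^{p_0}\le CN(\mu)^{p_0},\qquad
 \E[W-|\mu|]\le CN(\mu),\qquad
 \E N(Z_n)\le Cn^{-\delta}|\mu| .
\]
\end{lemma}

\begin{proof}
In case~(D) everything follows from $\E|Z_n|=m^n|\mu|$ and $N(\mu)=|\mu|/(1-m)$. Consider case~(C), write $p=p_0$, and add up the rows so that $\mu\in\M_1$. Since $\max_xP^n(0,x)\le Cn^{-d/2}$, we have $|\mu P^n|_p^p\le|\mu|\,(|\mu|_\infty\wedge C|\mu|n^{-d/2})^{p-1}$. As $d(p-1)/2>1$, this gives
\begin{equation}
\label{E:Nbound}
 N(\mu)\le C|\mu|^{1-\delta}|\mu|_\infty^\delta .
\end{equation}
Let $s(n)=\E|Z_n|_p^p$ for $\mu=\delta_0$, and $S_n=\sum_{k\le n}s(k)$. In the expansion
\[
 Z_n=\mu P^n+\sum_{k<n}\mu P^k(A_{-k}-P)A_{-k-1}\cdots A_{-n+1},
\]
the contributions of the individual rows of the $A_{-k}-P$ are martingale differences when $k$ runs downwards. Apply \eqref{E:mart} to each coordinate. With $\beta=\E|\phi(\eps)-\E\phi(\eps)|^p$ and $C$ depending only on $\N$ and $p$, we get
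$\E|Z_n|_p^p\le2|\mu P^n|_p^p+C\beta\sum_{k<n}|\mu P^k|_p^p\,s(n-1-k)$. Hence
\begin{equation}
\label{E:renew}
 \sum_{k\le n}\E|Z_k|_p^p\le(2+C\beta S_n)N(\mu)^p .
\end{equation}

Take $\mu=\delta_0$. The martingale $|Z_n|$ converges. Since $|\phi(\eps)|$ is nondegenerate, the increment $|Z_{n+1}|-|Z_n|$ exceeds a fixed multiple of $|Z_n|_\infty$ in absolute value with conditional probability bounded away from zero. So $|Z_n|_\infty\to0$ in probability. By \eqref{E:Nbound} and $\Gamma(p)<\infty$,
\begin{equation}
\label{E:Nzero}
 \E N(Z_l)^p\to0,\qquad l\to\infty .
\end{equation}
Applying \eqref{E:renew} from time $l$ onwards gives $S_n\le S_l+(2+C\beta S_n)\E N(Z_l)^p$. Taking $l$ large, we find $\sup_nS_n<\infty$.

Now \eqref{E:renew} is the first of the three inequalities. The second follows from it by \eqref{E:mart} and Doob's inequality. By convexity, $\E|Z_k|_p^p\le|\mu|^ps(k)$ for every $\mu$. The Markov property then gives $s(n)\le\Gamma(p)s(k)$ for $k\le n$, so that $s(n)\le C/n$. The third inequality follows from \eqref{E:Nbound} and H\"older's inequality.
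\end{proof}

Stopping times of the dual chain may involve independent randomization. We put $Z_\infty=0$.

\begin{lemma}
\label{L:peak}
We have $\alpha<\infty$, and $\E|Z_\tau|_\infty^\alpha\le|\mu|^\alpha$ for every stopping time $\tau$.
\end{lemma}

\begin{proof}
For $1\le q<\alpha$, the strong Markov property and \eqref{E:Gamma} give $\E|Z_\tau|_\infty^q\,\Gamma(q)\le\E W^q\le|\mu|^q\Gamma(q)$. Divide by $\Gamma(q)$ and let $q\uparrow\alpha$. By the local limit theorem, the convolution powers of $b$ satisfy $b^{*n}(0)^{1/n}\to|b|>1$. For $\mu=\delta_0$ we therefore have $\Pr(Z_n(0)>1)>0$ for some $n$, which excludes $\alpha=\infty$.
\end{proof}

We observe the dual chain each time its mass has roughly doubled. Let $U_1,U_2,\ldots$ be uniform on $[2,3]$, independent of each other and of everything else. Put $\sigma_0=0$ and
\[
 \sigma_k=\inf\{n>\sigma_{k-1}:|Z_n|\ge U_k|Z_{\sigma_{k-1}}|\},\qquad
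 \zeta_k=Z_{\sigma_k},\qquad \zeta^*=\max_k|\zeta_k| .
\]
Then $\{\zeta_k\}$ is a Markov chain that commutes with scalings and translations. Its mass at least doubles at each step until, after finitely many steps, it is absorbed at $0$. Also $\zeta^*\le W\le3\zeta^*$.

\begin{lemma}
\label{L:step}
Let $q\ge1$. Uniformly in $|\mu|=1$, and with $\delta$ not depending on $q$:
\begin{itemize}
\item[(i)] $\E|\zeta_1|^q\le C_q$;
\item[(ii)] $\E[|\zeta_1|^q;\sigma_1>n]\le C_qn^{-\delta}$;
\item[(iii)] $\E|\zeta_1|^q\to0$ as $|\mu|_\infty\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we may assume $q\ge2$. On $\{\sigma_1>n\}$ we have $|Z_n|\le3$, and by \eqref{E:mart} the conditional $q$th absolute moment of $|Z_{n+1}|-m|Z_n|$ is at most $C|Z_n|_2^q\le C|Z_n|_{p_0}^{p_0}$. Sum over $n$ and use Lemma~\ref{L:N}.

If $n<\sigma_1<\infty$, then $|Z_n|<U_1\le\sup_{k\ge n}|Z_k|$. By Lemma~\ref{L:N} this has probability at most $C\E N(Z_n)\le Cn^{-\delta}$. By Chebyshev's inequality and finite range dependence, $\Pr(\sigma_1\le n)\le\sum_{k\le n}\mathrm{Var}|Z_k|\le C_n|\mu|_\infty$. Now (ii) and (iii) follow from (i) and the Cauchy--Schwarz inequality.
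\end{proof}

Fix $\eta_*>0$ such that $\E|\zeta_1|^{\alpha+1}\le2^{-\alpha-2}$ whenever $|\mu|=1$ and $|\mu|_\infty<\eta_*$. Call $\mu\ne0$ \emph{localized} if $|\mu|_\infty\ge\eta_*|\mu|$.

\begin{lemma}
\label{L:level}
For $|\mu|=1$ and $B,B',n\ge1$,
\begin{gather}
\label{E:level}
 \Pr(\zeta^*\ge B)\le CB^{-\alpha},\\
\label{E:time}
 \Pr\bigl(\zeta^*\ge B,\ \exists k\ge1:\ |\zeta_{k-1}|<B',\ n<\sigma_k<\infty\bigr)
 \le CB^{-\alpha}n^{-\delta}\log^2(2B').
\end{gather}
\end{lemma}

\begin{proof}
Each interval $[2^j,2^{j+1})$ contains at most one $|\zeta_k|$. Let $2^{-j\alpha}y_j$ be the probability that it contains one. By Lemma~\ref{L:peak}, the probability that it contains the mass of a localized $\zeta_k$ is at most $(\eta_*2^j)^{-\alpha}$. Decompose according to the interval containing $|\zeta_{k-1}|$ and use Markov's inequality with exponent $\alpha+1$. For $j\ge1$ this gives
\[
 y_j\le2^{\alpha+1}\sum_{i<j}2^{i-j}\bigl(C\eta_*^{-\alpha}+2^{-\alpha-2}y_i\bigr)
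 \le C+\tfrac12\max_{i<j}y_i .
\]
So $(y_j)$ is bounded, which proves \eqref{E:level}.

On the event in \eqref{E:time} there is an $l$ with $|\zeta_{l-1}|<B'$ and $n'<\sigma_l-\sigma_{l-1}<\infty$, where $n'=n/\log_2(2B')$. Apply \eqref{E:level} at step $l$ and Lemma~\ref{L:step}(ii) at step $l-1$. The probability is then at most $CB^{-\alpha}(n')^{-\delta}\sum_l\E[|\zeta_l|^\alpha;|\zeta_l|<B']$. By \eqref{E:level}, the sum is at most $C\log(2B')$.
\end{proof}

% =====================================================================
\section{Harmonic functions of the dual chain}
\label{S:harmonic}

This section shows that a dual chain that grows must pass close to a fixed profile $v$. As a result it has only one harmonic function of the relevant size.

Let $\Lambda$ be a cube around the origin. Put $T(x,x+z)=b_z$ for $x\in\Lambda$ and $T(x,x+z)=a_z$ for $x\notin\Lambda$. Let $\lambda$ be the spectral radius of $\mu\mapsto\mu T$ on $\ell^1$. For each $n$ we have $\lambda^n\ge T^n(0,0)=b^{*n}(0)$ once $\Lambda$ is large. Hence $\lambda\to|b|$ as $\Lambda\uparrow\ZZ^d$, and we take $\Lambda$ so large that $\lambda>1$.

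The operator $T$ is a finite rank perturbation of an operator of norm $|a|<1$. Its spectrum outside the unit disc thus consists of poles of the resolvent. If the spectral radius of a positive irreducible operator is a pole, it is an algebraically simple eigenvalue with strictly positive left and right eigenvectors \cite[section~V.5]{Schaefer}. There is no other eigenvalue of modulus $\lambda$, because $T-a_0I$ is still positive. Therefore
\begin{equation}
\label{E:PF}
 \sup_{|\mu|\le1}|\lambda^{-n}\mu T^n-(\mu v')v|\to0,
\end{equation}
where $v\in\M_1$ satisfies $vT=\lambda v$ and $|v|=1$, the column vector $v'$ is bounded, and both are strictly positive. In particular $\lambda=|vT|<|b|$.

Write $v_y=v(\cdot-y)$ and $\mu\1=\sum_x\mu(x)$. For $0<\eta\le\eta_0=|v|_\infty/2$ put
\[
 \Rg_\eta=\{\mu\in\M:\ |\mu-(\mu\1)v_y|\le\eta|\mu|\text{ for some }y\in\ZZ^d\}.
\]
This set contains $0$, and $|\mu|_\infty\ge\eta_0|\mu|$ on it.

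\begin{lemma}
\label{L:pert}
Let $\Rg\subset\M$ be a Borel set that contains $0$ and is invariant under scaling, and let $\rho$ be the first $k\ge0$ with $\zeta_k\in\Rg$. Suppose that $\E\sum_{k<\rho}|\zeta_k|^\alpha\le C|\mu|^\alpha$ for all $\mu$. Then, for all small $\gamma>0$, $\E\sum_{k\le\rho}|\zeta_k|^{\alpha+\gamma}\le C'|\mu|^{\alpha+\gamma}$ for all $\mu$.
\end{lemma}

\begin{proof}
Let $h(\mu)$ be the first expectation, and put $h_\gamma(\mu)=|\mu|^\gamma h(\mu)$. For $\mu\notin\Rg$ with $|\mu|=1$ we have $\E h(\zeta_1)=h(\mu)-1$. By Lemma~\ref{L:step}(i), for small $\gamma$,
\[
 \E h_\gamma(\zeta_1)\le h(\mu)-1+C\,\E[|\zeta_1|^{\alpha+\gamma}-|\zeta_1|^\alpha]\le h_\gamma(\mu)-\tfrac12 .
\]
Scaling and summation give $\E\sum_{k<\rho}|\zeta_k|^{\alpha+\gamma}\le2h_\gamma(\mu)$. Lemma~\ref{L:step}(i) takes care of the term $k=\rho$.
\end{proof}

\begin{proposition}
\label{P:regen}
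Let $B\ge|\mu|$, and let $\rho(B)$ be the first $k$ such that either $\zeta_k=0$, or $|\zeta_k|\ge B$ and $\zeta_k\in\Rg_\eta$. For all $\gamma>0$ small enough, depending on $\eta$,
\begin{equation}
\label{E:regen}
 \E|\zeta_{\rho(B)}|^\alpha\le\eta_0^{-\alpha}|\mu|^\alpha,\qquad
 \E\sum_{k\le\rho(B)}|\zeta_k|^{\alpha+\gamma}\le C_{\eta,\gamma}\,|\mu|^\alpha B^\gamma .
\end{equation}
\end{proposition}

\begin{proof}
The first bound is Lemma~\ref{L:peak}. Write $\rho=\rho(|\mu|)$ for the hitting index of $\Rg_\eta$.\smallskip

{\it Step 1: there is $\pi>0$ such that $\Pr(\zeta_\rho\ne0)\ge\pi$ for all localized $\mu$.}
We may assume $|\mu|=1$ and $|\mu(0)|\ge\eta_*$. Given $n_1$, let $\mu'$ be the restriction of $\mu$ to the sites within distance $n_1$ of $\Lambda$. Consider the event that, for all $k<n_1$ and all $x$ within distance $2n_1$ of $\Lambda$, row $x$ of $A_{-k}$ is close to row $x$ of $T$. Its probability is positive and does not depend on $\mu$.

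If the rows are close enough, then on this event the chain started from $\mu'$ stays within distance $1$ of $\mu'T^n$ for $n\le n_1$. The chain started from $\mu-\mu'$ does not meet $\Lambda$ up to time $n_1$. Conditionally on the event, its mass is therefore a supermartingale up to that time, and stays below $2$ with probability at least $1/2$. In that case \eqref{E:PF} gives
\[
 |Z_n-\lambda^n(\mu'v')v|\le3+o(\lambda^n)\quad(n\le n_1),\qquad
 \eta_*v'(0)\le|\mu'v'|\le\sup v',
\]
uniformly in $\mu$ and $n_1$. So we can choose $n_0$ such that $Z_n\in\Rg_\eta$ for $n_0\le n\le n_1$, and then $n_1$ such that $|Z_{n_1}|\ge3\max_{n\le n_0}|Z_n|$. Some $\sigma_k$ then lies in $(n_0,n_1]$, which proves the claim.\smallskip

{\it Step 2.}
On $\{\zeta_\rho\ne0\}$ we have $\sum_{k<\rho}|\zeta_k|^\alpha\le|\zeta_\rho|^\alpha$. By Step~1 and the Markov property,
\[
 \pi\,\E\sum_{k<\rho}|\zeta_k|^\alpha\1(\zeta_k\text{ localized})\le\E|\zeta_\rho|^\alpha\le\eta_0^{-\alpha}|\mu|^\alpha .
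\]
One step multiplies the mean of $|\zeta_k|^\alpha$ by at most $C$, and by at most $1/2$ if $\zeta_k$ is not localized. The finite numbers $y_n=\E\sum_{k<\rho\wedge n}|\zeta_k|^\alpha$ thus satisfy $y_n\le C_\eta|\mu|^\alpha+y_n/2$. Lemma~\ref{L:pert} now gives \eqref{E:regen} for $B=|\mu|$.

For general $B$, \eqref{E:level} gives $\sum_k\E[|\zeta_k|^{\alpha+\gamma};|\zeta_k|<B]\le C_\gamma|\mu|^\alpha B^\gamma$. By Lemma~\ref{L:step}(i), the same bound holds for the first $\zeta_k$ of mass at least $B$. Apply the case already proved from that step onwards.
\end{proof}

\begin{definition}
A translation invariant function $F:\M_1\to\RR$ is called \emph{harmonic} if $F(0)=0$, $F(\mu)=\E F(Z_1)=\E F(\zeta_1)$ for all $\mu$, and
\begin{equation}
\label{E:Lip}
 |F(\mu)-F(\mu')|\le C|\mu-\mu'|\,(|\mu|+|\mu'|)^{\alpha-1}.
\end{equation}
\end{definition}

By \eqref{E:regen} and dominated convergence, a harmonic function satisfies $F(\mu)=\E F(\zeta_{\rho(B)})$.

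\begin{proposition}
\label{P:Liouville}
There is a harmonic function $e$, homogeneous of degree $\alpha$, with $|\mu|_\infty^\alpha\le e(\mu)\le|\mu|^\alpha$. Every harmonic function is a multiple of $e$.
\end{proposition}

\begin{proof}
{\it Existence.} We have $\Gamma(\alpha)=\infty$. Otherwise \eqref{E:Gamma} and Lemma~\ref{L:pert} with $\Rg=\{0\}$ would give $\Gamma(\alpha+\gamma)<\infty$, contrary to the definition of $\alpha$. For $q<\alpha$ put $e_q(\mu)=\E W^q/\Gamma(q)$. The functions $e_q^{1/q}$ are $1$-Lipschitz on a separable space, so $e_q$ converges pointwise to some $e$ along a sequence $q\uparrow\alpha$. Both $e_q(\mu)-\E e_q(Z_1)$ and $e_q(\mu)-\E e_q(\zeta_1)$ lie between $0$ and $(3|\mu|)^q/\Gamma(q)$, which tends to zero. With \eqref{E:Gamma}, this shows that $e$ has the stated properties.\smallskip

{\it A maximum principle.} If $F$ is harmonic and $F(sv)\le0$ for all $s>0$, then $F\le0$. Indeed, \eqref{E:Lip} gives $F(\zeta)\le C\eta|\zeta|^\alpha$ on $\Rg_\eta$. So $F(\mu)\le C\eta\,\eta_0^{-\alpha}|\mu|^\alpha$ by \eqref{E:regen}, and $\eta$ is arbitrary.\smallskip

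{\it Uniqueness.} Let $F$ be harmonic. The function $h(s)=F(sv)/e(sv)$ is bounded. Put $\beta=\sup_s\{h(\lambda s)-h(s)\}$ and
\[
 G(\mu)=\beta e(\mu)-\lambda^{-\alpha}F(\lambda\mu)+F(\mu).
\]
Then $G$ is harmonic, $G\ge0$ by the maximum principle, and $s_n^{-\alpha}G(s_nv)\to0$ for some sequence $s_n$.

For each $\eta>0$, the event $|vA_0-\lambda v|\le\eta$ has a probability $\pi_\eta>0$. To see this, make $A_0$ close to $T$ on a large finite set and apply Markov's inequality outside it. Hence $G(sv)\ge\pi_\eta\{G(\lambda sv)-C\eta s^\alpha\}$. By induction, $s_n^{-\alpha}G(\lambda^js_nv)\to0$ for every $j\ge0$, that is, $h(\lambda^{j+1}s_n)-h(\lambda^js_n)\to\beta$. Summing over $j$ and using that $h$ is bounded, we find $\beta=0$. Thus $F(\lambda\mu)\le\lambda^\alpha F(\mu)$, and the same argument for $-F$ gives equality.

The numbers $s$ with $F(s\,\cdot)=s^\alpha F$ form a closed subgroup of $(0,\infty)$. It contains the eigenvalue $\lambda$ for every large cube $\Lambda$. These eigenvalues converge to $|b|$ without being equal to it, so the subgroup is all of $(0,\infty)$. Hence $h$ is constant, and the maximum principle gives $F=h(1)e$.
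\end{proof}

From now on $\Lambda$, and with it $v$, is fixed.

% =====================================================================
\section{Linearization of extremes}
\label{S:linear}

We return to the nonlinear chain. Put $D_t=X_t-PX_{t-1}$. In case~(C), $D_t$ has mean zero given $\F_{t-1}$, and
\begin{equation}
\label{E:MA}
 \mu(X_t-\theta)=\sum_{k\ge0}\mu P^kD_{t-k}.
\end{equation}
Indeed, $P^nX_{t-n}(x)=\E[X_t(x)\mid\F_{t-n}]$ converges in $L^1$. The limit does not depend on $x$, because $|P^n(x,\cdot)-P^n(x',\cdot)|\to0$. The limit at time $t+1$ is $P$ applied to the limit at time $t$, so it does not depend on $t$ either. By ergodicity it equals $\theta$.

From \eqref{E:MA} and \eqref{E:mart} we obtain
\begin{equation}
\label{E:dust}
 \|\mu(X_0-\theta)\|_p\le C_p(1+\|X_o\|_p)N(\mu),\qquad p\ge p_0 .
\end{equation}
In case~(D) this inequality is trivial.

Suppose $p\ge1$ and $\E X_o^p<\infty$. By Condition~\ref{C:phi}, $R_o\in L^q$ for $q=p/(1-\kappa)$. A test function satisfies $|H(w)-H(w')|\le C|w-w'|(|w|^r+|w-w'|^r)$ for every $r>0$. Take $r=p+\kappa-1$, so that $1/q+r/p=1$. H\"older's inequality then gives, for random vectors $\xi$ and $\xi'$,
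\begin{equation}
\label{E:Holder}
 \E|H(\xi)-H(\xi')|\le C\bigl(\|\xi\|_p+\|\xi-\xi'\|_q\bigr)^{p+\kappa}.
\end{equation}

If $\tau$ is a stopping time of the dual chain, then, given $\tau<\infty$ and the dual chain up to $\tau$, the process $(X_{t-\tau},\eps_{t-\tau})_{t\le0}$ has the law of $(X_t,\eps_t)_{t\le0}$. We use this without further comment, and read $Z_\tau X_{-\tau}$ as $0$ when $\tau=\infty$.

\begin{proposition}
\label{P:upper}
There is $\gamma_0>0$ such that, for every test function $H$ and all $\mu,\mu'\in\M$,
\begin{gather}
\label{E:onestep}
 \E|H(\mu X_0)-H(\zeta_1X_{-\sigma_1})|\le C(|\mu|^{\alpha+\gamma_0}\wedge1),\\
\label{E:upper}
 \Pr(|\mu X_0|>1)\le C|\mu|^\alpha,\\
\label{E:LipX}
 \E|H(\mu X_0)-H(\mu'X_0)|\le C|\mu-\mu'|\,(|\mu|+|\mu'|)^{\alpha-1}.
\end{gather}
\end{proposition}

\begin{proof}
Let $p\in[p_0,\alpha)$ be such that $\E X_o^p<\infty$. We claim that the left-hand side of \eqref{E:onestep} is at most $C_p|\mu|^{p+\gamma}$, with $\gamma>0$ not depending on $p$. We may assume that $|\mu|$ is small. With $\tau=\sigma_1\wedge n$, the left-hand side is at most
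\[
 \E|H(\mu X_0)-H(Z_\tau X_{-\tau})|
 +\E[|H(Z_nX_{-n})|;\sigma_1>n]
 +\E[|H(\zeta_1X_{-\sigma_1})|;\sigma_1>n].
\]
The matrix $Z_k\1(\sigma_1>k)$ has mass at most $3|\mu|$ and is independent of $R_{-k}$. By \eqref{E:dual} and \eqref{E:Holder}, the first term is therefore at most $C(n|\mu|)^{p+\kappa}$. In the second term $\theta|Z_n|$ is small, so that $|H(Z_nX_{-n})|\le C|Z_n(X_{-n}-\theta)|^p$. By \eqref{E:dust} and Lemma~\ref{L:N}, this term is at most
\[
 C\,\E[N(Z_n)^p;\sigma_1>n]\le C|\mu|^{p-1}\E N(Z_n)\le C|\mu|^pn^{-\delta}.
\]
By Lemma~\ref{L:step}(ii), the third term is at most $C\,\E[|\zeta_1|^p;\sigma_1>n]\le C|\mu|^pn^{-\delta}$. The choice $n=\lceil|\mu|^{-\kappa/(2\alpha+2)}\rceil$ proves the claim.

Now take $H\ge\1(|\cdot|>1)$ and $|\mu|<1$. Apply the claim at each step until the mass reaches $1$ or the chain is absorbed. By \eqref{E:level},
\[
 \Pr(|\mu X_0|>1)\le C|\mu|^\alpha+C\sum_{j\ge0:\,2^j|\mu|<1}2^{-j\alpha}(2^j|\mu|)^{p+\gamma}.
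\]
With $\mu=\delta_0/u$, this shows that $X_o$ has all moments of order less than $(p+\gamma)\wedge\alpha$. Starting from $p_0$, after finitely many repetitions we can take $p>\alpha-\gamma/2$. The claim then gives \eqref{E:onestep}, and the last display gives \eqref{E:upper}.

By \eqref{E:upper}, $\E[X_0(x);E]\le C\Pr(E)^{1-1/\alpha}$ for every event $E$. Taking for $E$ the event that $H(\mu X_0)$ or $H(\mu'X_0)$ is nonzero yields \eqref{E:LipX}.
\end{proof}

The next proposition is the representation of extremes announced in the introduction. Put $V_t(y)=v_yX_t$. This is a stationary ergodic field.

\begin{proposition}
\label{P:rep}
Let $0<\eta\le\eta_0$ and $B\ge|\mu|$. Put $\tau=\sigma_{\rho(B)}$, $\zeta=Z_\tau$ and $Q=\zeta\1$. Let $y$ be the first site, in a fixed enumeration, with $|\zeta-Qv_y|\le\eta|\zeta|$. There is $\gamma=\gamma(\eta)>0$ such that, for every test function $H$,
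\begin{align}
\label{E:rep1}
 \E|H(\mu X_0)-H(\zeta X_{-\tau})|&\le C_\eta B^\gamma|\mu|^\alpha,\\
\label{E:rep2}
 \E|H(\mu X_0)-H(QV_{-\tau}(y))|&\le(C\eta+C_\eta B^\gamma)|\mu|^\alpha .
\end{align}
Moreover $Q=0$ or $|Q|\ge B$, and for $K\ge1$,
\begin{equation}
\label{E:Q}
 \E|Q|^\alpha\le C|\mu|^\alpha,\qquad \E[|Q|^\alpha;|Q|>KB]\le C_\eta K^{-\gamma}|\mu|^\alpha .
\end{equation}
The constants $C$ do not depend on $\eta$.
\end{proposition}

\begin{proof}
Take $\gamma\le\gamma_0$ as in Proposition~\ref{P:regen}. Summing \eqref{E:onestep} over the steps $k<\rho(B)$ and using \eqref{E:regen} gives \eqref{E:rep1}. Since $|Q|=|\zeta|$, \eqref{E:regen} also gives \eqref{E:Q}. Finally, \eqref{E:rep2} follows from \eqref{E:rep1}, \eqref{E:LipX} and \eqref{E:Q}.
\end{proof}

The proposition also applies to several time points. Let $I\subset\ZZ^{1+d}$ be finite and write $X_I=(X_i)_{i\in I}$. By stationarity, and adding a coordinate if necessary, we may suppose that $o\in I$ and that all times in $I$ are nonnegative. Iterating \eqref{E:AR} gives $X_I=\mu_IX_0+R_I$. Here $\mu_I\in\M$ is a function of $A_1,A_2,\ldots$, its mass is at least $1$ and has all moments, and $R_I\in L^q$ for all $q<\alpha/(1-\kappa)$. By \eqref{E:Holder} with $p$ close to $\alpha$,
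\begin{equation}
\label{E:window}
 \E|H(X_I/u)-H(\mu_IX_0/u)|=o(u^{-\alpha}),\qquad u\to\infty .
\end{equation}

% =====================================================================
\section{Multivariate regular variation}
\label{S:MRV}

\begin{theorem}
\label{T:MRV}
Under Conditions~\ref{C:phi}--\ref{C:stat}, there is $0\le c<\infty$ such that
\begin{equation}
\label{E:tail}
 \lim_{u\to\infty}u^\alpha\Pr(\mu X_0>u)=c\,e(\mu),\qquad\mu\in\M_1 .
\end{equation}
In particular $u^\alpha\Pr(X_o>u)\to c$. We have $c=0$ if and only if $X_o$ is essentially bounded. If $c>0$, then for every finite $I\subset\ZZ^{1+d}$ and every test function $H$,
\begin{equation}
\label{E:MRV}
 \lim_{u\to\infty}\frac{\E H(X_I/u)}{\Pr(X_o>u)}=\int H\,\rmd\nu_I .
\end{equation}
Here $\nu_I$ is a measure on $[0,\infty)^I\setminus\{0\}$, homogeneous of order $-\alpha$, that depends only on the law of $\phi(\eps)$.
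\end{theorem}

\begin{proof}
{\it Step 1: linear functionals.}
Let $H$ be a test function of one variable, and put $F_u(\mu)=u^\alpha\E H(\mu X_0/u)$. By \eqref{E:LipX}, every sequence $u\to\infty$ has a subsequence along which $F_u$ converges uniformly on compact subsets of $\M_1$. The limit $F$ satisfies \eqref{E:Lip}. By dominated convergence, \eqref{E:onestep} gives $F(\mu)=\E F(\zeta_1)$, while \eqref{E:dual} and \eqref{E:Holder} give $F(\mu)=\E F(Z_1)$. So $F$ is a multiple of $e$, by Proposition~\ref{P:Liouville}.

It follows that the bounded function $h(s)=s^{-\alpha}\E H(sV_o)$ satisfies
\[
 \omega_K(B)=\sup_{1\le t\le K}|h(tB)-h(B)|\to0,\qquad B\downarrow0,
\]
for every $K$. Apply Proposition~\ref{P:rep} to $\mu=sv$ with $s\le B$. By \eqref{E:rep2},
\[
 |s^\alpha h(s)-\E[Q^\alpha h(Q)]|\le(C\eta+C_\eta B^\gamma)s^\alpha .
\]
From $e(sv)=\E e(\zeta)$ and \eqref{E:Lip} we get $|\E Q^\alpha-s^\alpha|\le C\eta s^\alpha$. Together with \eqref{E:Q}, these bounds give
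\[
 \sup_{s\le B}|h(s)-h(B)|\le C\eta+C_\eta(B^\gamma+K^{-\gamma})+C\omega_K(B).
\]
Choose first $\eta$ small, then $K$ large, then $B$ small. We see that $h(s)$ converges as $s\downarrow0$.

Squeezing an indicator between two nearby dilates of a test function, we conclude that $u^\alpha\Pr(V_o>u)$ has a limit, which we call $c\,e(v)$. All limit points of $F_u$ are multiples of $e$ with the same value at $v$. Hence $F_u$ converges, and \eqref{E:tail} follows.\smallskip

{\it Step 2: if $c=0$, then $\Pr(X_o>u)\le Cu^{-\alpha-\gamma}$.}
Take $\eta=\eta_0$ and $\mu=s\delta_0$ in Proposition~\ref{P:rep}. We have $s^\alpha=\E e(\zeta)\le\E|\zeta|^\alpha$ and $\E|\zeta|^{\alpha+\gamma}\le Cs^\alpha B^\gamma$. By H\"older's inequality,
\begin{equation}
\label{E:lower}
 \Pr(\zeta\ne0)\ge C^{-1}(s/B)^\alpha .
\end{equation}
If $\zeta\ne0$, then $|\zeta|_\infty\ge\eta_0B$. For $H\ge\1(\cdot>1)$, \eqref{E:rep1} therefore yields
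\[
 C^{-1}(s/B)^\alpha\,\Pr\bigl(X_o>1/(\eta_0B)\bigr)\le\E H(sX_o)+Cs^\alpha B^\gamma .
\]
Divide by $s^\alpha$ and let $s\downarrow0$.\smallskip

{\it Step 3: the bound of Step 2 fails if $X_o$ is unbounded.}
Let $\mu=\delta_0$. We first show that, for fixed $k$ and $x$,
\begin{equation}
\label{E:push}
 \Pr\bigl(X_o<\tfrac23Z_k(x)u\bigm|X_{-k}(x)>u\bigr)\to0,\qquad u\to\infty .
\end{equation}
All coordinates of $\phi$ are positive. So Condition~\ref{C:phi} implies that, for each $\eta'>0$, the inequality
\[
 X_t(y)\ge(1-\eta')(A_tX_{t-1})(y)-\sqrt u
\]
holds with conditional probability, given $\F_{t-1}$, tending to one uniformly in $X_{t-1}$. If it holds for $-k<t\le0$ and $\|y\|\le k$, then $X_o\ge(1-\eta')^kZ_k(x)X_{-k}(x)-\sqrt u\sum_{l<k}|Z_l|$. This proves \eqref{E:push}.

Now take $\tau$ and $\zeta$ as in Step~2, with $s=1$ and $B$ large. Split $\{\zeta\ne0\}$ according to the value $k$ of $\tau$ and the first site $x$ where $\zeta$ is maximal. Each of these disjoint events is independent of the corresponding $X_{-k}(x)$. By \eqref{E:push}, Fatou's lemma and \eqref{E:lower},
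\[
 \liminf_{u\to\infty}\frac{\Pr(X_o>\eta_0Bu/2)}{\Pr(X_o>u)}\ge C^{-1}B^{-\alpha}.
\]
For large $B$ the right-hand side exceeds $(\eta_0B/2)^{-\alpha-\gamma/2}$. Iterating contradicts the bound of Step~2, so $c>0$.\smallskip

{\it Step 4: several coordinates.}
Let $Q_\eta$ be the vector $Q$ of Proposition~\ref{P:rep} for the random initial value $\mu_I$ and $B=|\mu_I|$. Its law depends only on $\eta$, $I$ and the law of $\phi(\eps)$. Apply \eqref{E:rep2} conditionally on $\mu_I$, to $\mu_I/u$ and $B=|\mu_I|/u$. With \eqref{E:window}, \eqref{E:tail} and dominated convergence, we find
\[
 \limsup_{u\to\infty}\Bigl|u^\alpha\E H(X_I/u)-c\,e(v)\int_0^\infty\E H(zQ_\eta)\,\rmd(-z^{-\alpha})\Bigr|\le C\eta .
\]
So the limit in \eqref{E:MRV} exists and equals the limit of $e(v)\int_0^\infty\E H(zQ_\eta)\,\rmd(-z^{-\alpha})$ as $\eta\downarrow0$. It is a positive, homogeneous linear functional of $H$, and by \eqref{E:upper} it has no mass at infinity.
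\end{proof}

In the rest of this section and in the next two, $X_o$ is assumed to be unbounded.

\begin{corollary}
\label{C:chain}
As $u\to\infty$, conditionally on $X_o>u$ and in the sense of finite-dimensional distributions,
\[
 \bigl(X_o/u,\,(X_t/X_o)_{t\in\ZZ}\bigr)\dto\bigl(Y,\,(M_t)_{t\in\ZZ}\bigr).
\]
Here $\Pr(Y>y)=y^{-\alpha}$ for $y\ge1$, and the back-and-forth tail chain $\{M_t\}$ is independent of $Y$. Its law depends only on that of $\phi(\eps)$. Moreover:
\begin{itemize}
\item[(i)] for $t\ge1$, $M_t=A_t'M_{t-1}$, where $A'_1,A'_2,\ldots$ are independent copies of $A_1$, independent of $(M_s)_{s\le0}$;
\item[(ii)] for $\mu=\delta_0$ and bounded measurable $f$,
\[
 \E[f(Z_1,\ldots,Z_n)\mid X_o>u]\to\E[f(Z_1,\ldots,Z_n)\,e(Z_n)].
\]
\end{itemize}
\end{corollary}

\begin{proof}
The convergence is \eqref{E:MRV} in polar form. For (i), note that $\Pr(|R_i|>\eta u)=o(u^{-\alpha})$ for all $\eta>0$, and that $A_1,A_2,\ldots$ are independent of $\F_0$. For (ii), $X_o-Z_nX_{-n}$ has a finite moment of order larger than $\alpha$. Apply \eqref{E:tail} conditionally on the dual chain, with \eqref{E:upper} for domination.
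\end{proof}

Forward in time the tail chain thus follows the linearized recursion. Backward in time the matrices are weighted by $e(Z_n)$, which takes the place of the weight $|M|^\alpha$ in the adjoint relation of \cite{Segers}.

% =====================================================================
\section{Clusters of extremes}
\label{S:clusters}

The first two lemmas replace the anticlustering and mixing conditions of extreme value theory.

\begin{lemma}
\label{L:AC}
Fix $s\ge0$. If the sets $J_u\subset\{(t,x):t\le s\}$ have $o(u^\alpha)$ elements, then
\[
 \lim_{L\to\infty}\limsup_{u\to\infty}u^\alpha
 \Pr\bigl(X_o>u,\ X_j>u\text{ for some }j\in J_u\text{ with }\|j\|>L\bigr)=0 .
\]
More precisely, if $J_u$ has $J$ elements, then for $1/u\le B\le1$ the expression under the limits is at most $CB^{\gamma_0}+CB^{-\alpha}(L^{-\delta/2}+Ju^{-\alpha})$.
\end{lemma}

\begin{proof}
Start the dual chain from $\delta_0$. Sum \eqref{E:onestep} over the steps of $\zeta_k/u$ with mass below $B$, and use \eqref{E:level}. This gives
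\[
 \Pr(X_o>u,\ \zeta^*<Bu)\le CB^{\gamma_0}u^{-\alpha}.
\]

We may assume $L\ge6(s+1)$. For a power of two $n\ge L/6$, let $J^n=\{j\in J_u:3n<\|j\|\le6n\}$ and $B_n=n^{d+2}\wedge Bu$. By \eqref{E:time},
\[
 \Pr\bigl(\zeta^*\ge Bu,\ \max_{l\le n}|Z_l|<B_n\bigr)\le C(Bu)^{-\alpha}n^{-\delta}\log^2(2n).
\]
The variables $Z_0,\ldots,Z_n$ depend only on the $\eps_t(y)$ with $-n<t\le0$ and $\|y\|<n$. By \eqref{E:MC}, the $X_j$ with $j\in J^n$ are determined by $\F_{-n}$ and the $\eps_t(y)$ with $t>-n$ and $\|y\|>n$. The two families are therefore independent. By \eqref{E:level} and \eqref{E:upper},
\[
 \Pr\bigl(\max_{l\le n}|Z_l|\ge B_n,\ \max_{j\in J^n}X_j>u\bigr)
 \le CB_n^{-\alpha}u^{-\alpha}\#J^n
 \le Cu^{-\alpha}\bigl\{n^{-1}+(Bu)^{-\alpha}\#J^n\bigr\}.
\]
Sum the last two displays over $n$.
\end{proof}

For a test function $H$ of the coordinates in $I$, write $H_i=H(X_{i+I}/u)$.

\begin{lemma}
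\label{L:mix}
Suppose that $r=r(u)$ grows at least as fast as some positive power of $u$. Then, with $C_\ell=\{0,\ldots,\ell-1\}^{1+d}$,
\[
 \lim_{\ell\to\infty}\limsup_{u\to\infty}u^\alpha\,
 \E\Bigl|\ell^{-1-d}\sum_{i\in C_\ell}\E[H_i\mid\F_{-r}]-\E H_o\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
Normalize $I$ as for \eqref{E:window}, and fix $\eta$, $B$ and $K$. On $\{|\mu_I|\le Bu\}$, apply Proposition~\ref{P:rep} to $\mu_I/u$. Redefine $Q$ to be $0$ if $|\mu_I|>Bu$, if $|Q|>KB$, or if $\tau>r$. Put $\tilde H_o=H(QV_{-\tau}(y))$.

The first of these three events has probability $o(u^{-\alpha})$. So has the event $\{0<|Q|\le KB,\ \tau>r\}$, by \eqref{E:time}. Hence \eqref{E:window}, \eqref{E:rep2}, \eqref{E:Q} and \eqref{E:upper} give
\begin{equation}
\label{E:tildeH}
 \limsup_{u\to\infty}u^\alpha\,\E|H_o-\tilde H_o|\le C\eta+C_\eta(B^\gamma+K^{-\gamma}).
\end{equation}
Define $\tilde H_i$ by shifting the whole construction by $i$. On $\{\tau=n\}$, the variables $Q$ and $y$ are determined by the $U_k$ and the innovations after time $-n$, and so is that event. For $i\in C_\ell$ we thus have
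\[
 \E[\tilde H_i\mid\F_{-r}]=\sum_{n\le r}\sum_{x}\int_{q\ne0}
 \E[H(qV_{i+(-n,x)})\mid\F_{-r}]\ \Pr(\tau=n,\,y=x,\,Q\in\rmd q).
\]
The mixing measure does not depend on $i$, and its mass is $\Pr(Q\ne0)\le C(Bu)^{-\alpha}$. By Jensen's inequality and stationarity, the expression in the lemma, with $\tilde H$ in place of $H$, is at most
\[
 CB^{-\alpha}\sup_{|q|\le KB}\E\Bigl|\ell^{-1-d}\sum_{i\in C_\ell}H(qV_i)-\E H(qV_o)\Bigr| .
\]
This bound does not involve $u$. It tends to zero as $\ell\to\infty$ by the mean ergodic theorem, since $\{H(qV_o):|q|\le KB\}$ is compact in $L^1$. Finally, the right-hand side of \eqref{E:tildeH} can be made arbitrarily small.
\end{proof}

The measures $\nu_I$ are consistent, and we drop the subscript. Let $g$ be a real test function. In integrals with respect to $\nu$, the symbol $g_j$ denotes $g$ with its coordinates shifted by $j$. For bounded measurable $G$ on $\RR$, put
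\begin{equation}
\label{E:GL}
 G^L=G\Bigl(\sum_{j\le o,\,\|j\|\le L}g_j\Bigr)-G\Bigl(\sum_{j<o,\,\|j\|\le L}g_j\Bigr),
 \qquad \Pi_g[G]=\lim_{L\to\infty}\int G^L\,\rmd\nu .
\end{equation}
The integrand vanishes outside $\{g_o\ne0\}$, a set of finite measure. By Lemma~\ref{L:AC}, the limit exists uniformly in $|G|\le1$. So $\Pi_g$ is a finite signed measure on $\RR$ of total mass zero.

Let $n\to\infty$ through real values, let $b_n\to\infty$ with $b_n\le n$, and put
\[
 a_n=(c\,n\,b_n^d)^{1/\alpha}.
\]
A \emph{step function} $f$ is a finite linear combination of indicators of bounded rectangles in $\RR^{1+d}$. We write $f_n(t,x)=f(t/n,x/b_n)$ and
\[
 S_{n,u}=\sum_if_n(i)\,g(X_{i+I}/u).
\]

\begin{theorem}
\label{T:Poisson}
Assume Conditions~\ref{C:phi}--\ref{C:stat}, with $X_o$ unbounded. For every real test function $g$, the measure $\Pi_g$ is nonnegative on $\RR\setminus\{0\}$. For every step function $f$,
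\begin{equation}
\label{E:Poisson}
 \lim_{n\to\infty}\E\exp(\rmi S_{n,a_n})=\exp\int\psi_g(f(z))\,\rmd z,
 \qquad \psi_g(s)=\int(e^{\rmi sy}-1)\,\Pi_g(\rmd y).
\end{equation}
Moreover, for bounded Lipschitz $G$ with $G(0)=0$,
\begin{equation}
\label{E:block}
 \lim_{n\to\infty}\lim_{u\to\infty}(u/a_n)^\alpha\,\E G(S_{n,u})=\int\Pi_g[G(f(z)\,\cdot)]\,\rmd z .
\end{equation}
\end{theorem}

\begin{proof}
Let $S_{\le i}$ and $S_{<i}$ be the partial sums in lexicographic order. Then $G(S_{n,u})=\sum_i\{G(S_{\le i})-G(S_{<i})\}$. There are $O(nb_n^d)$ terms, and term $i$ vanishes unless $g_i\ne0$, an event of probability $O(u^{-\alpha})$. For fixed $L$, all but $o(nb_n^d)$ of the indices $i$ are such that $f_n$ is constant within distance $L$ of $i$.

For such $i$, Lemma~\ref{L:AC} allows us to discard the summands $j<i$ with $\|j-i\|>L$. As $u\to\infty$, the error in $L^1$ is at most $\{\omega(L)+o(1)\}u^{-\alpha}$, where $\omega(L)\to0$ does not depend on $n$ or $i$. What remains of term $i$ is the shift of a test function of the form \eqref{E:GL}. Theorem~\ref{T:MRV} now gives \eqref{E:block}. Taking $G\ge0$ and $f$ an indicator shows that $\Pi_g\ge0$ away from zero.

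For \eqref{E:Poisson}, take $u=a_n$ and $r=\lfloor\sqrt n\rfloor$. Let $S(t)$ be the sum over the times up to $t$, and $\Phi_n(t)=\E e^{\rmi S(t)}$. Then $|\Phi_n(t+1)-\Phi_n(t)|\le C/n$, and
\[
 \Phi_n(t)-1=\sum_{i=(t',x):\,t'\le t}\E\bigl[e^{\rmi S_{\le i}}-e^{\rmi S_{<i}}\bigr].
\]
Partition $\ZZ^{1+d}$ into translates of $C_\ell$. Up to $o(1)$, we may keep only the cubes that lie before time $t$ and on whose $L$-neighbourhood $f_n$ is constant. Consider such a cube, with first time $t_0$ and with $f_n=s$ on it.

The support of $f_n$ contains $O(rb_n^d)=o(u^\alpha)$ points with time between $t_0-2r$ and $t_0+\ell$. Let $H$ be the function $G^L$ of \eqref{E:GL} for $G(y)=e^{\rmi sy}$. By Lemma~\ref{L:AC}, for $i$ in the cube,
\[
 \E\bigl|e^{\rmi S_{\le i}}-e^{\rmi S_{<i}}-e^{\rmi S(t_0-2r)}H_i\bigr|\le\{\omega(L)+o(1)\}u^{-\alpha}.
\]
The factor $e^{\rmi S(t_0-2r)}$ is common to the cube and, for large $n$, is $\F_{t_0-r}$-measurable. Apply Lemma~\ref{L:mix} to the real and imaginary parts of $H$. In the expected sum over the cube we may then replace $H_i$ by $\E H_o$, at a cost per site of $u^{-\alpha}$ times a quantity that vanishes as $n\to\infty$ and then $\ell\to\infty$. Also $nb_n^d\,\E H_o\to\int H\,\rmd\nu$.

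Let $n$, $\ell$ and $L$ tend to infinity, in this order. We find that every locally uniform limit point $\Phi$ of $s\mapsto\Phi_n(\lfloor ns\rfloor)$ satisfies
\[
 \Phi(s)=1+\int_{-\infty}^s\Phi(s')\int_{\RR^d}\psi_g(f(s',x))\,\rmd x\,\rmd s' .
\]
This equation has a unique solution, which gives \eqref{E:Poisson}.
\end{proof}

\begin{corollary}
\label{C:max}
The number $\vartheta=\Pr(YM_j\le1\text{ for all }j<o)$ is positive. For $y>0$, the points $(t/n,x/b_n)$ with $X_t(x)>a_ny$ converge in law to a compound Poisson process on $\RR^{1+d}$, whose clusters have intensity $\vartheta y^{-\alpha}$. In particular,
\[
 \Pr\Bigl(\max_{1\le t\le n,\ x\in[1,b_n]^d}X_t(x)\le a_ny\Bigr)\to\exp(-\vartheta y^{-\alpha}).
\]
Both $\vartheta$ and the law of the cluster sizes depend only on the law of $\phi(\eps)$.
\end{corollary}

\begin{proof}
Approximate $g(w)=\1(w_o>y)$ by test functions that agree with it outside $(y,y+\eta)$. As $\eta\downarrow0$, the probability that the sums differ vanishes uniformly in large $n$. By Lemma~\ref{L:AC}, the corresponding measures converge to $\Pi_g$ in total variation. So \eqref{E:Poisson} holds for $g$, and the intensity of the clusters is $-\Pi_g(\{0\})=\vartheta y^{-\alpha}$.

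Let $\vartheta_K$ be defined like $\vartheta$, with the restriction $\|j\|\le K$. By Lemma~\ref{L:AC} there is an $L$ with the following property. For every $K$ and large $u$, given $X_o>u$, with probability at least $1/2$ there is no exceedance of $u$ at any $j<o$ with $L<\|j\|\le L+K$. In that case the first exceedance in $\{\|j\|\le L\}$ has no earlier one within distance $K$. By stationarity, $1/2\le\#\{j:\|j\|\le L\}\,\vartheta_K$. Let $K\to\infty$.
\end{proof}

% =====================================================================
\section{Stable limits}
\label{S:stable}

In this section we are in case~(C), and we assume $\sum_zz\,\E\phi_z(\eps)=0$. Let $(\mathcal P_s)_{s\ge0}$ be the semigroup of the Brownian motion with covariance matrix $\sum_zzz^\top\E\phi_z(\eps)$. Take $b_n=\sqrt n$, so that $a_n=(cn^{1+d/2})^{1/\alpha}$.

\begin{theorem}
\label{T:stable}
In this setting, assume Conditions~\ref{C:phi}--\ref{C:stat}, with $X_o$ unbounded and $\alpha<2$. There is $0<K_\phi<\infty$, depending only on the law of $\phi(\eps)$, with the following property. Let $\mathcal S$ be the independently scattered stable random measure on $\RR^{1+d}$ with
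\[
 \E e^{-s\mathcal S(E)}=\exp\{K_\phi\,\mathrm{vol}(E)\,s^\alpha\},\qquad s\ge0 .
\]
Then, jointly for finitely many $s\in\RR$ and compactly supported continuous $h:\RR^d\to\RR$,
\begin{equation}
\label{E:stable}
 \frac1{a_n}\sum_xh\Bigl(\frac x{\sqrt n}\Bigr)\bigl\{X_{\lfloor ns\rfloor}(x)-\theta\bigr\}
 \dto\int_{-\infty}^s\int_{\RR^d}\mathcal P_{s-s'}h(x)\,\mathcal S(\rmd s',\rmd x).
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1: two inequalities.}
Put $\bar X_t(x)=\sum_{z\in\N}X_{t-1}(x+z)$. Given $\F_{t-1}$, the $L^2$ norm of $D_t(x)$ is at most $C\{1+\bar X_t(x)\}$. We claim that for deterministic $c_i$,
\begin{equation}
\label{E:weak}
 \Pr\Bigl(\Bigl|\sum c_iD_i\Bigr|>u\Bigr)\le Cu^{-\alpha}\sum|c_i|^\alpha .
\end{equation}
To see this, split the terms according to whether $|c_i|(1+\bar X_i)\le u$ or not. Apply \eqref{E:mart} with exponent $2$ to the first part and with an exponent in $(1,\alpha)$ to the second. By \eqref{E:upper}, each part gives the required bound.

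Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define a test function $g^\eta$ by
\[
 g^\eta_i=\chi\bigl(\bar X_i/(\eta u)\bigr)\,\bigl\{(-\eta^{-1})\vee(D_i/u)\wedge\eta^{-1}\bigr\}.
\]
The variables $D_i\{1-\chi(\bar X_i/(\eta u))\}$ are conditionally centred, with variance at most $C(\eta u)^{2-\alpha}$ if $\eta u\ge1$. Also $\Pr(|D_i|>u/\eta)\le C(\eta/u)^\alpha$. For a step function $f$ and $\eta u\ge1$, it follows that
\begin{equation}
\label{E:trunc}
 \Pr\Bigl(\Bigl|\sum f_n(i)(D_i/u-g_i^\eta)\Bigr|>1\Bigr)\le C_f(a_n/u)^\alpha(\eta^{2-\alpha}+\eta^\alpha).
\end{equation}

{\it Step 2: convergence to a stable law.}
Put $\mathcal S_n(f)=a_n^{-1}\sum f_n(i)D_i$. Use Theorem~\ref{T:Poisson}, and \eqref{E:trunc} for $u=a_n$ and multiples of $f$. It follows that $\mathcal S_n(f)$ converges in law, and that its limit is also the limit as $\eta\downarrow0$ of the compound Poisson laws \eqref{E:Poisson} for $g^\eta$.

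Take for $f$ the indicator of the unit cube. By the convergence criterion for infinitely divisible laws \cite[Theorem~8.7]{Sato}, $\psi_{g^\eta}$ converges to a L\'evy--Khintchine exponent $\psi$. Its L\'evy measure $\Pi$ satisfies $\Pi_{g^\eta}[G]\to\Pi[G]$ for bounded continuous $G$ vanishing near zero. For every step function we then have
\[
 \E\exp\{\rmi\mathcal S_n(f)\}\to\exp\int\psi(f(z))\,\rmd z .
\]
Like $\nu$, the exponent $\psi$ depends only on the law of $\phi(\eps)$. From the identity
\[
 \mathcal S_n(\1_{[0,s]\times[0,\sqrt s]^d})=s^{(1+d/2)/\alpha}\,\mathcal S_{sn}(\1_{[0,1]^{1+d}})
\]
we get $\psi(sy)=s^\alpha\psi(y)$ for $s>0$. So the limit is strictly $\alpha$-stable, or zero.\smallskip

{\it Step 3: the limit is not zero.}
Write $D_t=D_t'+R_t$ with $D_t'=(A_t-P)X_{t-1}$, and let sums run over $[1,n]\times[1,\sqrt n]^d$. The $R_i$ are conditionally centred and lie in $L^q$ for some $q\in(\alpha,2)$. By \eqref{E:mart}, $a_n^{-1}\sum R_i\to0$ in $L^q$.

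The $D'_i$ are martingale differences in lexicographic order. Since $a_z<b_z$ for all $z$, the variable $|D_i'|$ exceeds a fixed multiple of $\bar X_i$ with conditional probability bounded away from zero. Apply this at the first $i$ with $\bar X_i>a_n$. For $1<p<\alpha$, Burkholder's lower bound and Corollary~\ref{C:max} give, for large $n$,
\[
 \E\Bigl|a_n^{-1}\sum D_i'\Bigr|^p\ge C^{-1}\E\max_i|D_i'/a_n|^p\ge C^{-1}\Pr(\max_i\bar X_i>a_n)\ge C^{-1}.
\]
Inequality \eqref{E:weak} holds for $D'$ as well, so these $p$th powers are uniformly integrable. Hence $a_n^{-1}\sum D'_i$ does not tend to zero in probability, and $\psi\ne0$.\smallskip

{\it Step 4: the field.}
Put $\mu_n(x)=h(x/\sqrt n)$. By \eqref{E:MA}, the left-hand side of \eqref{E:stable} equals $a_n^{-1}\sum c_n(i)D_i$, where $c_n(t,\cdot)=\mu_nP^{\lfloor ns\rfloor-t}$ for $t\le ns$ and $c_n(t,\cdot)=0$ otherwise.

We claim that $c_n(\lfloor ns'\rfloor,\lfloor\sqrt nx\rfloor)$ converges in $L^\alpha(\RR^{1+d})$ to
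\[
 F(s',x)=\1(s'\le s)\,\mathcal P_{s-s'}h(x).
\]
On bounded time intervals this follows from the central limit theorem. The remote past is controlled by
\[
 \sum_{k>Kn}|\mu_nP^k|_\alpha^\alpha\le C|\mu_n|^\alpha\sum_{k>Kn}k^{-d(\alpha-1)/2}\le Cn^{1+d/2}K^{1-d(\alpha-1)/2},
\]
where the exponent of $K$ is negative. Approximate $F$ by step functions and use \eqref{E:weak}. The characteristic function of $a_n^{-1}\sum c_n(i)D_i$ at $1$ then converges to $\exp\int\psi(F)$. The same argument applies to linear combinations, which gives joint convergence.\smallskip

{\it Step 5: there are no negative jumps.}
In Step~4 take $h\ge0$, not identically zero, and let $f\ge0$ be a step function. Let $G\ge0$ be bounded and Lipschitz, with support in $(-\infty,-3]$.

Since $X\ge0$, we have $\sum c_n(i)D_i\ge-\theta|\mu_n|$. Let $u>\theta|\mu_n|$. Then $G(\sum f_n(i)g_i^\eta)$ vanishes unless the event in \eqref{E:trunc} occurs or $|\sum\{c_n(i)-f_n(i)\}D_i|>u$. By \eqref{E:block}, \eqref{E:trunc} and \eqref{E:weak},
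\[
 \int\Pi_{g^\eta}[G(f(z)\,\cdot)]\,\rmd z\le C_f(\eta^{2-\alpha}+\eta^\alpha)+C\int|F-f|^\alpha .
\]
Letting $\eta\downarrow0$ gives $\Pi[G]\int f^\alpha\le C\int|F-f|^\alpha$. Letting $f\to F$ gives $\Pi[G]=0$. Thus $\Pi$ is concentrated on $(0,\infty)$, and $\psi$ is the exponent of $\mathcal S$ for some $K_\phi>0$.
\end{proof}

The restriction $\alpha<2$ marks a real change of behaviour. If $\alpha>2$, then $\E|D_o|^q<\infty$ for some $q>2$, by \eqref{E:upper}. The sums $\sum_xf_n(t,x)D_t(x)$ are martingale differences in $t$ with $L^q$ norm $O(n^{d/4})$, so Lyapunov's condition holds. Their conditional variances are sums of local functions of $X$, to which the ergodic theorem applies. By the martingale central limit theorem \cite{HH}, $n^{-(d+2)/4}\sum f_n(i)D_i$ then has a centred Gaussian limit with variance $\int f^2\sum_z\E[D_0(0)D_0(z)]$. We do not treat the fluctuations at $\alpha=2$, and $\alpha=1+2/d$ is excluded by Condition~\ref{C:mass}.

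% =====================================================================
\section{Examples}
\label{S:examples}

We first show that Condition~\ref{C:stat} can be met. Continuity of $\Psi$ is used here for existence only.

\begin{proposition}
\label{P:exist}
Assume Conditions~\ref{C:phi} and \ref{C:mass}, that $\XX$ is closed, and that $\Psi$ is continuous in its first argument. Then \eqref{E:MC} has a solution satisfying Condition~\ref{C:stat}. In case~{\rm(C)}, its mean $\theta$ can be prescribed in the convex hull of $\XX$.
\end{proposition}

\begin{proof}
Start the chain at time $0$ from a bounded, translation invariant field. In case~(D), $\E X_t(0)\le m\E X_{t-1}(0)+C\{1+\E X_{t-1}(0)\}^{1-\kappa}$, so the means stay bounded.

In case~(C), take the initial values independent with mean $\theta$, and fix $p=p_0\in(1+2/d,\alpha\wedge2)$. Put $y_t=1+\max_{s\le t}\|X_s(0)\|_p$, which is finite. As in \eqref{E:dust}, $\|\mu(X_s-\theta)\|_p\le Cy_tN(\mu)$ for $s\le t$. Going back $l$ steps in \eqref{E:dual} gives
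\[
 y_t\le C_l+C\|N(Z_l)\|_p\,y_t+C_ly_t^{1-\kappa}.
\]
By \eqref{E:Nzero}, $y_t$ is bounded.

The chain is Feller. Hence any weak limit point of the Ces\`aro means of the laws of $X_t$ is invariant, translation invariant, and has a finite moment of order $p_0$. Consider the corresponding stationary solution. Its shift invariant events belong, up to null sets, to $\bigcap_t\F_t$. Conditioning on them does not affect the innovations, so almost every ergodic component is again a solution. In case~(C), the bound $\|\mu(X_0-\theta)\|_p\le CN(\mu)$ passes to the limit. By \eqref{E:Nbound}, spatial averages then converge to $\theta$, so the components have mean $\theta$.
\end{proof}

In the first three examples, $p$ is a symmetric probability with support $\N$, and $\phi_z(\eps)=\xi p(z)$. Here $\xi>0$ is nondegenerate, with mean one and finite moments of all orders.

\begin{example}
\label{Ex:alpha}
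The range of Theorem~\ref{T:stable} is not empty. Let $d\ge3$ and $1+2/d<r<2$. Let $\xi$ take two values, one of which is $K$, with probability $K^{-r}$.

For $1+2/d<q<r$ we have $\E|\xi-1|^q\to0$ as $K\to\infty$. The derivation of \eqref{E:renew}, with exponent $q$, needs no assumption on $\alpha$. For large $K$ it shows that $S_n$ is bounded, so $\alpha\ge q$ by \eqref{E:mart}. For $q>r$ and large $K$, $\E|Z_n|^q\ge\{p(0)^q\E\xi^q\}^n\to\infty$. Hence $\alpha\to r$ as $K\to\infty$.
\end{example}

\begin{example}
\label{Ex:SHE}
Let $d\ge3$ and $\alpha>1+2/d$, and consider the nonlinear stochastic heat equation
\[
 X_t(x)=PX_{t-1}(x)+\sigma\bigl(PX_{t-1}(x)\bigr)\{\xi_t(x)-1\}.
\]
Assume that $\sigma$ is continuous, that $0<\sigma(y)\le y$ for $y>0$, and that $\sigma(y)=y+O(y^{1-\kappa})$ as $y\to\infty$. An instance is $\sigma(y)=y^2/(1+y)$, but $\sigma$ need be neither Lipschitz nor monotone. By Proposition~\ref{P:exist}, there is an ergodic stationary solution for every mean $\theta>0$.

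Every such solution is unbounded. Suppose that $X\le K$. With positive probability, the average of $X_0$ over a large cube is at least $\theta$, and $\xi_t(x)-1$ exceeds a fixed positive number on that cube for as long as we please. The average then grows by a fixed amount at each step, which is impossible.

So all results of sections~\ref{S:MRV} and~\ref{S:clusters} apply, and so does Theorem~\ref{T:stable} if $\alpha<2$. The function $\sigma$ and the density $\theta$ affect the limits only through the constant $c$.

Some positivity of $\sigma$ is needed. For $\sigma(y)=(y-1)_+$, every constant $\theta\le1$ is a solution, so the bounded alternative in Theorem~\ref{T:MRV} does occur.
\end{example}

\begin{example}
\label{Ex:BRW}
Let $X_t(x)$ count particles. At each step, every particle makes a jump with law $p$. It is then replaced by a random number of children, drawn from a law attached to its new space-time point. These laws are independent and identically distributed, with means $\xi_t(x)$. Assume that the unconditional number of children has all moments.

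By \eqref{E:mart}, Condition~\ref{C:phi} holds with $\kappa=1/2$. If $d\ge3$ and $\alpha>1+2/d$, there is an ergodic equilibrium at every density $\theta>0$. It is unbounded, because all particles at a site may stay there and have two or more children. The occupation numbers thus have an exact Pareto tail and the tail chain of Corollary~\ref{C:chain}. If $\alpha<2$, their fluctuations are given by \eqref{E:stable}.
\end{example}

\begin{example}
\label{Ex:wall}
Let $d\ge1$ and let $\phi$ be as in Condition~\ref{C:phi}, with $m<1$. Consider the recursion $X_t(x)=1\vee(A_tX_{t-1})(x)$, in which $\log X$ is a randomly growing interface above a hard wall. It satisfies Condition~\ref{C:phi}, and so does any nonnegative recursion that differs from it by a bounded measurable term, such as a threshold model.

Whenever $X_t\ge1\vee A_tX_{t-1}$, we have $X_o\ge W$ for $\mu=\delta_0$, so that $X_o$ is unbounded. The tail is then exactly Pareto even if $\phi(\eps)$ takes only two values. The periodic oscillations familiar from the arithmetic case of the scalar theory cannot occur.
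\end{example}

\begin{example}
\label{Ex:frozen}
As in \cite[Example~7.5]{Segers}, information can be hidden in the parity of the state. Take $\phi$ as in Example~\ref{Ex:wall} and $\XX=\{0,1,2,\ldots\}$, and put
\[
 X_t(x)=2\bigl\lfloor(A_tX_{t-1})(x)/2\bigr\rfloor+2+3\cdot\1\bigl(X_{t-1}(x)\text{ is odd}\bigr).
\]
The parities never change. Start the construction of Proposition~\ref{P:exist} from an arbitrary ergodic field of zeros and ones. The result is an unbounded ergodic solution whose parities have that law.

There are therefore uncountably many such solutions. Unless the parities are constant, these solutions are not mixing in time and are not functions of the innovations. Their spatial dependence can be as strong as ergodicity permits. Nevertheless, by Theorem~\ref{T:MRV} and Corollary~\ref{C:max}, they all have the same tail index, the same tail chain, and the same compound Poisson limit for their exceedances.
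\end{example}

% =====================================================================
\begin{thebibliography}{99}\small

\bibitem{ABB} Alsmeyer, G., Brofferio, S. and Buraczewski, D. (2023). Asymptotically linear iterated function systems on the real line. {\em Ann. Appl. Probab.} {\bf 33}, 161--199.

\bibitem{BP} Basrak, B. and Planini\'c, H. (2021). Compound Poisson approximation for regularly varying fields with application to sequence alignment. {\em Bernoulli} {\bf 27}, 1371--1408.

\bibitem{BS} Basrak, B. and Segers, J. (2009). Regularly varying multivariate time series. {\em Stochastic Process. Appl.} {\bf 119}, 1055--1080.

\bibitem{DH} Davis, R. A. and Hsing, T. (1995). Point process and partial sum convergence for weakly dependent random variables with infinite variance. {\em Ann. Probab.} {\bf 23}, 879--917.

\bibitem{Goldie} Goldie, C. M. (1991). Implicit renewal theory and tails of solutions of random equations. {\em Ann. Appl. Probab.} {\bf 1}, 126--166.

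\bibitem{GuLi} Gu, Y. and Li, J. (2020). Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher. {\em SIAM J. Math. Anal.} {\bf 52}, 5422--5440.

\bibitem{GLP} Guivarc'h, Y. and Le Page, \'E. (2016). Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 52}, 503--574.

\bibitem{HH} Hall, P. and Heyde, C. C. (1980). {\em Martingale Limit Theory and Its Application.} Academic Press, New York.

\bibitem{Jak} Jakubowski, A. (1997). Minimal conditions in $p$-stable limit theorems II. {\em Stochastic Process. Appl.} {\bf 68}, 1--20.

\bibitem{JS} Jan{\ss}en, A. and Segers, J. (2014). Markov tail chains. {\em J. Appl. Probab.} {\bf 51}, 1133--1153.

\bibitem{JunkF} Junk, S. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

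\bibitem{JunkL} Junk, S. Local limit theorem for directed polymers beyond the $L^2$-phase. arXiv:2307.05097.

\bibitem{JL} Junk, S. and Lacoin, H. The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

\bibitem{Kesten73} Kesten, H. (1973). Random difference equations and renewal theory for products of random matrices. {\em Acta Math.} {\bf 131}, 207--248.

\bibitem{Kesten74} Kesten, H. (1974). Renewal theory for functionals of a Markov chain with general state space. {\em Ann. Probab.} {\bf 2}, 355--386.

\bibitem{LZ} Lygkonis, D. and Zygouras, N. (2022). Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 58}, 65--104.

\bibitem{MW} Mikosch, T. and Wintenberger, O. (2014). The cluster index of regularly varying sequences with applications to limit theory for functions of multivariate Markov chains. {\em Probab. Theory Related Fields} {\bf 159}, 157--196.

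\bibitem{Mirek} Mirek, M. (2011). Heavy tail phenomenon and convergence to stable laws for iterated Lipschitz maps. {\em Probab. Theory Related Fields} {\bf 151}, 705--734.

\bibitem{Perfekt} Perfekt, R. (1994). Extremal behaviour of stationary Markov chains with applications. {\em Ann. Appl. Probab.} {\bf 4}, 529--548.

\bibitem{Sato} Sato, K. (1999). {\em L\'evy Processes and Infinitely Divisible Distributions.} Cambridge University Press.

\bibitem{Schaefer} Schaefer, H. H. (1974). {\em Banach Lattices and Positive Operators.} Springer, Berlin.

\bibitem{Segers} Segers, J. (2007). Multivariate regular variation of heavy-tailed Markov chains. arXiv:math/0701411.

\bibitem{Smith} Smith, R. L. (1992). The extremal index for a Markov chain. {\em J. Appl. Probab.} {\bf 29}, 37--45.

\end{thebibliography}

\end{document}
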